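\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}
\title{Homological finiteness properties of ascending HNN extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20J05; Secondary 20F65, 43A07}
\begin{abstract}
We study the type $FP_n$ of ascending HNN extensions whose base need not be finitely presented. We construct a torsion-free group of type $F_\infty$ and of infinite cohomological dimension that does not contain Thompson's group $F$, which solves Problem 21.140 of the Kourovka Notebook. The same criterion gives, for every $n$, an amenable group of type $F_n$ that is not elementary amenable.
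\end{abstract}
\maketitle

\section{Introduction}

This paper is about groups that have strong finiteness properties and yet are infinite dimensional. A group $G$ is of type $F_n$ if some $K(G,1)$ has finitely many cells of dimension at most $n$. It is of type $FP_n$ if the trivial module $\Z$ has a projective $\Z G$-resolution that is finitely generated in degrees at most $n$. The types $F_\infty$ and $FP_\infty$ require this for every $n$.

Brown and Geoghegan proved in \cite{BG} that Thompson's group $F$ is of type $F_\infty$. It was the first torsion-free group of this type with infinite cohomological dimension. Many relatives of $F$ were later shown to have the same properties, and they contain $F$. This led to the following question \cite[Problem 21.140]{Kourovka}.

\medskip
{\bf Problem} {\it Does every torsion-free group of type $F_\infty$ and of infinite cohomological dimension contain a copy of $F$?}

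\medskip
We show that the answer is negative. Our criterion resembles one in the work of Kochloukova and Lima on fibre products. For an extension $A\to G\to Q$ with $A$ of type $FP_n$ and $Q$ of type $FP_{n+2}$, they showed in \cite[Section 3]{KL} that $G$ is of type $FP_{n+1}$ exactly when the $Q$-coinvariants of $H_n(A,\prod\Z G)$ vanish. So the obstruction carried by $A$ need not be zero, provided the quotient acts on it suitably. We consider an ascending HNN extension
$$E=\langle B,t\mid t^{-1}bt=\varphi(b),\ b\in B\rangle ,$$
where $\varphi$ is an injective endomorphism of $B$. The stable letter induces an operator $T$ on $H_*(B,\prod \Z E)$, defined in Section \ref{criterion}.

\medskip
{\bf Theorem A} {\it Let $B$ be finitely generated and $n\geq 1$. Suppose that $1-T$ is bijective on $H_i(B,\prod\Z E)$ for $1\le i\le n-1$ and for every direct product $\prod \Z E$. Then $E$ is of type $FP_n$.}

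\medskip
Theorem A is only a tool, and an argument of the same kind appears in \cite[Appendix A]{BM}. The next theorem is our main result.

\medskip
{\bf Theorem B} {\it Every finitely presented group of finite cohomological dimension embeds in a torsion-free group $E$ of type $F_\infty$ such that

a) $E$ contains $\Z^r$ for every $r$, so it has infinite cohomological dimension;

b) $E=N\rtimes\Z$, and every finitely presented subgroup of $N$ has finite cohomological dimension;

c) no non-trivial finitely presented subgroup $P$ of $E$ contains a copy of $P\times P$.

\noindent In particular $E$ does not contain Thompson's group $F$.}

\medskip
The closest earlier results are the recent higher-dimensional Higman embedding theorems. Bartholdi and Mikhailov embedded every finitely presented group in a group of type $F_n$ \cite{BM}. A group of type $F_\infty$ containing all finitely presented groups was constructed in \cite{OAI}. The two methods are combined in \cite[Appendix A]{BM} to embed every countable group in a group of type $FP_\infty$. These constructions start from a universal group, so the groups they produce contain $F$.

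We borrow from this work the system of triples of \cite{BM} and the filling argument of \cite{OAI}, \cite{BM}. These are Lemma \ref{triples} and Proposition \ref{filling} below. We include proofs, but we do not claim them as new. What is new in Theorem B is the base group. It replaces the universal group by a limit of groups of finite cohomological dimension, and still has a finitely presented ascending HNN extension.

Our second application concerns Day's problem of whether amenable groups are elementary amenable. Grigorchuk found a finitely generated counterexample in \cite{Gr84} and a finitely presented one in \cite{Gr98}. Bartholdi and Vir\'ag \cite{BV}, building on \cite{GZ}, found a finitely presented amenable group that is not even subexponentially amenable. We do not know of earlier examples of type $F_n$ for all $n$.

\medskip
{\bf Theorem C} {\it Let $n\ge 2$. Every finitely generated amenable contracting self-similar group embeds in an amenable group of type $F_n$. In particular there is an amenable group of type $F_n$ that is neither elementary amenable nor subexponentially amenable.}

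\medskip
The group in Theorem C depends on $n$. We do not obtain such a group of type $F_\infty$.

\section{Preliminaries on the type $FP_n$ and on systems of triples}

\subsection{Preliminaries on the type $FP_n$}
Resolutions consist of left modules, and coefficient modules are right modules. We write $\otimes_G$ for $\otimes_{\Z G}$. For $2\le n\le\infty$, a finitely presented group of type $FP_n$ is of type $F_n$ \cite[Ch.~VIII]{Brownbook}. We use the Bieri--Eckmann criterion in the following form.

\begin{lemma}\label{BE}\cite[Section 1]{Bieri} Let $G$ be a group and $n\ge1$.

a) If $M$ is a $\Z G$-module of type $FP_n$, then $Tor_i^{\Z G}(-,M)$ commutes with direct products for $i\le n-1$.

b) If $G$ is finitely generated and $H_i(G,\prod\Z G)=0$ for $1\le i\le n-1$ and all direct products, then $G$ is of type $FP_n$.
\end{lemma}

\begin{lemma}\label{dim}\cite[VIII.2]{Brownbook} If $G$ acts cellularly on a contractible complex of dimension $d$, and all cell stabilisers have cohomological dimension at most $c$, then $\cd G\le c+d$.
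\end{lemma}

The next result is due to Bridson, Howie, Miller and Short.

\begin{theorem}\label{VSP}\cite{BHMS} Let $P_1,\dots,P_r$ be finitely presented groups, $r\geq 2$. A subgroup of $P_1\times\dots\times P_r$ whose image in every $P_i\times P_j$, $i<j$, has finite index is finitely presented.
\end{theorem}

\subsection{Preliminaries on systems of triples}
Let $V$ be a finite set and $\mathcal T$ a set of ordered triples $(i,j,k)$ of distinct elements of $V$. For a group $G$ take copies $G_v=\{g_v\mid g\in G\}$, $v\in V$. Let $K(G)$ be the quotient of their free product by the relations
\begin{equation}\label{Krel}
[g_i,h_j]=1,\quad g_k=g_ig_j\qquad\text{for } g,h\in G,\ (i,j,k)\in\mathcal T .
\end{equation}
It is enough to impose (\ref{Krel}) for $g,h$ in a generating set of $G$. Indeed, once $G_i$ and $G_j$ commute, the map $g\mapsto g_ig_j$ is a homomorphism.

\begin{lemma}\label{triples}\cite[Sections 3, 4]{BM} There are $V$, $\mathcal T$ and an element $0\in V$ with the following properties.

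a) In $\Z^V$ the basis vector $e_0$ is an integral combination of the vectors $e_i+e_j-e_k$, $(i,j,k)\in\mathcal T$.

b) For every group $G$, the groups $G_v$ for $v\in V$ and $G_i\times G_j$ for $(i,j,k)\in\mathcal T$ embed in $K(G)$. Moreover $K(G)$ acts on a contractible $2$-complex with cell stabilisers isomorphic to $1$, $G$ or $G\times G$.
\end{lemma}

\begin{proof} We recall the construction. Let $\Lambda$ be the incidence graph of the Fano plane, which is cubic, bipartite and of girth $6$. Choose a perfect matching and cut one matching edge into two halves $a$ and $b$. Let $V$ consist of $a$, $b$, the remaining edges and a symbol $0$. Each vertex of $\Lambda$ gives a triple, formed by its three edges with the matching edge last. Add the triple $(b,0,a)$.

Add up the vectors $e_i+e_j-e_k$ over the side of $\Lambda$ that meets $b$, and subtract those of the other side. The result is $e_a-e_b$. Adding $e_b+e_0-e_a$ proves a).

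The incidence graph $\Lambda'$ of $V$ and $\mathcal T$ has girth at least $12$. Consider the simple complex of groups on the cone over $\Lambda'$ with the trivial group at the apex, $G$ at each $v\in V$ and $G\times G$ at each triple. The three entries of a triple map to the two factors and to the diagonal. Its direct limit is $K(G)$.

Give each triangle the Euclidean angles $\pi/6$ at the apex, $\pi/2$ at $v$ and $\pi/3$ at the triple. The links in the local developments are, respectively, $\Lambda'$, a complete bipartite graph, and the incidence graph of the elements of $G\times G$ with the cosets of the three subgroups above. These subgroups meet pairwise trivially, so the three girths are at least $12$, $4$ and $6$. Hence the complex of groups is non-positively curved, and b) follows from \cite[II.12.28]{BH}.
\end{proof}

From now on $V$, $\mathcal T$ and $0$ are fixed as in Lemma \ref{triples}.

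\section{A criterion for ascending HNN extensions}\label{criterion}

Let $B$, $\varphi$ and $E$ be as in the introduction. Let $I$ be a set and $\Pi=(\Z E)^I$. Let $C$ be a free $\Z B$-resolution of $\Z$.

For an endomorphism $\theta$ of $B$, a {\it $\theta$-map} is an augmentation preserving chain map $f:C\to C$ of abelian groups such that $f(bc)=\theta(b)f(c)$ for $b\in B$. By the comparison theorem $\theta$-maps exist, and any two are homotopic by a homotopy that is semilinear in the same sense. A semilinear map sends a finitely generated submodule into a finitely generated submodule.

For a $\varphi$-map $f$ we set
$$T(m\otimes c)=mt\otimes f(c).$$
Since $bt=t\varphi(b)$, this defines chain endomorphisms of $\Pi\otimes_B C$ and of $\Z E\otimes_BC$. On homology $T$ does not depend on $f$. Likewise $T^k$ is induced by $m\otimes c\mapsto mt^k\otimes g(c)$ for any $\varphi^k$-map $g$.

The following result is Theorem A.

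\begin{theorem}\label{A} Let $B$ be finitely generated. If $1-T$ is bijective on $H_i(B,\Pi)$ for $1\le i\le n-1$ and every $I$, then $E$ is of type $FP_n$.
\end{theorem}

\begin{proof} The augmented chain complex of the Bass--Serre tree is an exact sequence
$$0\to\Z[E/B]\stackrel{\delta}{\longrightarrow}\Z[E/B]\to\Z\to0,\qquad \delta(gB)=gB-gtB .$$
The complex $\Z E\otimes_BC$ is a free resolution of $\Z[E/B]$, and $1-T$ lifts $\delta$. Applying $Tor_*^{\Z E}(\Pi,-)$ we obtain exact sequences
$$H_i(B,\Pi)\stackrel{1-T}{\longrightarrow}H_i(B,\Pi)\to H_i(E,\Pi)\to H_{i-1}(B,\Pi)\stackrel{1-T}{\longrightarrow}H_{i-1}(B,\Pi).$$
Since $B$ is finitely generated, $H_0(B,\Pi)=\Z[E/B]^I$ by Lemma \ref{BE} a). On this group $1-T$ is $\delta$ in each coordinate, so it is injective. Thus $H_i(E,\Pi)=0$ for $1\le i\le n-1$, and Lemma \ref{BE} b) applies.
\end{proof}

For the rest of this section $B$ is finitely generated, $C_0=\Z B$ and $C_1$ is finitely generated. We call $\theta$ {\it $n$-bounded} if there is a $\theta$-map $f$ such that $f(C_p)$ lies in a finitely generated submodule of $C_p$ for all $p\le n$. The identity is $1$-bounded.

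\begin{cor}\label{bounded} If some power $\varphi^k$ is $n$-bounded, then $E$ is of type $FP_n$.
\end{cor}

\begin{proof} Fix a basis of each $C_p$. The natural map $\Pi\otimes_BC_p\to(\Z E\otimes_BC_p)^I$ is injective. Its image consists of the families that involve, all together, only finitely many basis elements.

Let $g$ be a $\varphi^k$-map showing that $\varphi^k$ is $n$-bounded, and put $U(m\otimes c)=mt^k\otimes g(c)$. Let $z=(z_\iota)$ be a cycle of $\Pi\otimes_BC$ of degree $i$, where $1\le i\le n-1$. As $\Z E\otimes_BC$ is exact in positive degrees, $z_\iota=\partial y_\iota$ for some $y_\iota$. The family $(Uy_\iota)$ involves only finitely many basis elements of $C_{i+1}$. So it is an element of $\Pi\otimes_BC_{i+1}$, and its boundary is $Uz$. Hence $T^k=0$ on $H_i(B,\Pi)$, so $1-T$ is bijective and Theorem \ref{A} applies.
\end{proof}

The next proposition follows \cite[Section 5, Appendix A]{BM} and \cite{OAI}. The use of the K\"unneth formula in this way goes back to Baumslag, Dyer and Heller \cite{BDH}.

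\begin{prop}\label{filling} Let $\alpha_v$, $v\in V$, be endomorphisms of $B$ with $\alpha_0=\varphi$. Suppose that for all $(i,j,k)\in\mathcal T$ and $b,b'\in B$
$$[\alpha_i(b),\alpha_j(b')]=1\quad\text{and}\quad\alpha_k(b)=\alpha_i(b)\alpha_j(b).$$
Then $E$ is of type $FP_\infty$.
\end{prop}

\begin{proof} We show that if $n\geq1$ and $\theta$ is $n$-bounded, then $\varphi\theta^2$ is $(n+1)$-bounded. Starting from the identity, this gives an $n$-bounded power of $\varphi$ for every $n$, and Corollary \ref{bounded} completes the proof.

{\bf Step 1.} Let $f$ be a $\theta$-map with $f(C_p)\subseteq D_p$ for $p\le n$, where $D_p$ is a finitely generated submodule of $C_p$. Let $Z$ be the group of cycles in $D_n$. For additive maps $g,g':C_n\to C_n$ write $g\approx g'$ if $(g-g')(Z)\subseteq\partial Q$ for some finitely generated submodule $Q$ of $C_{n+1}$. This is an equivalence relation, compatible with integral combinations.

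If $g$ and $g'$ are $\eta$-maps for the same endomorphism $\eta$, then $g\approx g'$. Indeed, for a homotopy $h$ between them we have $(g-g')(Z)\subseteq\partial h(D_n)$.

{\bf Step 2.} Choose an $\alpha_v$-map $a_v$ for each $v$. We claim that
\begin{equation}\label{add}
a_kf\approx a_if+a_jf\qquad\text{for }(i,j,k)\in\mathcal T.
\end{equation}
The complex $C\otimes_\Z C$ is a free resolution of $\Z$ over $B\times B$. Choose augmentation preserving chain maps $\Delta:C\to C\otimes C$ and $\mu:C\otimes C\to C$, semilinear over the diagonal and over the homomorphism $(b,b')\mapsto\alpha_i(b)\alpha_j(b')$ respectively. With $\varepsilon$ the augmentation, put
$$\Delta_1(c)=\big((1\otimes\varepsilon)\Delta c\big)\otimes1,\qquad\Delta_2(c)=1\otimes\big((\varepsilon\otimes1)\Delta c\big).$$

Let $C'$ be the part of $C$ in degrees at most $n$. Its homology is $\Z$ in degree $0$, free abelian in degree $n$, and zero elsewhere. By the K\"unneth formula, $1\otimes\varepsilon$ and $\varepsilon\otimes1$ induce an isomorphism
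$$H_n(C'\otimes C')\simeq H_n(C')\oplus H_n(C').$$
For $z\in Z$ the cycle $\Delta z-\Delta_1z-\Delta_2z$ is sent to zero by both maps. So it equals $\partial y$ for some $y\in\bigoplus_{p=1}^nC_p\otimes C_{n+1-p}$.

The element $(f\otimes f)y$ lies in the image of the finitely generated $\Z[B\times B]$-module $\bigoplus_{p=1}^nD_p\otimes D_{n+1-p}$, which does not depend on $z$. Therefore
$$\mu(f\otimes f)\Delta\approx\mu(f\otimes f)\Delta_1+\mu(f\otimes f)\Delta_2 .$$
The three composites are an $\alpha_k\theta$-map, an $\alpha_i\theta$-map and an $\alpha_j\theta$-map. So (\ref{add}) follows from Step 1.

{\bf Step 3.} By (\ref{add}) and Lemma \ref{triples} a) we have $a_0f\approx0$. Say $a_0f(Z)\subseteq\partial Q$ with $Q$ finitely generated. In degrees at most $n$ put $g=a_0f^2$. In these degrees the image of $g$ lies in finitely generated submodules.

For a basis element $e$ of $C_{n+1}$ we have $f(\partial e)\in Z$. So we can choose $g(e)\in Q$ with $\partial g(e)=g(\partial e)$. Extend $g$ semilinearly to $C_{n+1}$, and then to higher degrees by exactness. We obtain a $\varphi\theta^2$-map with $g(C_{n+1})\subseteq Q$, as required.
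\end{proof}

\section{A group of type $F_\infty$ without Thompson's group $F$}

In this section we prove Theorem B. Let $A=\langle Y\mid R_A\rangle$ be a finite presentation of a group of finite cohomological dimension. For the solution of the Problem one may take $A=1$. Consider the finite alphabet
$$X=Y\sqcup\{x,y,u\}\sqcup\{s_v\mid v\in V\setminus\{0\}\}.$$
Number its letters $1,\dots,|X|$, and for the letter $\xi$ with number $l$ put $y_\xi=x^lyx^{-l}$. Define endomorphisms $\sigma_v$, $v\in V$, of the free group $F(X)$ by
$$\sigma_0(\xi)=u^{-1}y_\xi\, u\,y_\xi^{-1},\qquad\sigma_v(\xi)=s_v^{-1}\sigma_0(\xi)s_v\quad(v\ne0).$$
Write $\sigma=\sigma_0$. Let $R_0$ be the finite set consisting of $R_A$ and the words
$$[\sigma_i(\xi),\sigma_j(\eta)],\quad\sigma_k(\xi)^{-1}\sigma_i(\xi)\sigma_j(\xi)\qquad\text{for }\xi,\eta\in X,\ (i,j,k)\in\mathcal T .$$

\begin{lemma}\label{step} Let $R$ be any subset of $F(X)$, and put
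$$G=\langle X\mid R\rangle,\qquad G^+=\langle X\mid R_0\cup\sigma(R)\rangle.$$

a) Each $\sigma_v$ induces an injective homomorphism $G\to G^+$.

b) The groups $G\times G$ and $A*F(x,y)$ embed in $G^+$.

c) If $\cd G<\infty$, then $\cd G^+<\infty$.
\end{lemma}

\begin{proof} By Lemma \ref{triples} b) all the groups $G_v$ embed in $K(G)$. So we can form the multiple HNN extension
$$L=\langle K(G),\,s_v\ (v\neq0)\mid s_v^{-1}g_0s_v=g_v,\ g\in G\rangle$$
and the free product $M=L*A*F(x,y)$. For $\xi\in X$ we write $\xi_v$ for the copy in $G_v$ of the generator $\xi$ of $G$.

The elements $y_\xi$, $\xi\in X$, freely generate a free subgroup of $M$. So do the elements $\xi_0y_\xi$, because the retraction $M\to F(x,y)$ sends $\xi_0y_\xi$ to $y_\xi$. Hence
$$M'=\langle M,u\mid u^{-1}y_\xi u=\xi_0y_\xi,\ \xi\in X\rangle$$
is an HNN extension of $M$.

The group $M'$ has a presentation on the letters of $X$ and the letters $\xi_v$. Its relations are
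\begin{itemize}
\item $R_A$, and a copy of $R$ in the letters $\xi_v$ for each $v$;
\item the relations (\ref{Krel}) on the generators;
\item $s_v^{-1}\xi_0s_v=\xi_v$ and $u^{-1}y_\xi u=\xi_0y_\xi$.
\end{itemize}
The last relations say exactly that $\xi_v=\sigma_v(\xi)$, and we use them to eliminate the letters $\xi_v$. What remains is $R_0$ together with the sets $\sigma_v(R)$, and each of these is conjugate to $\sigma(R)$. Thus $M'=G^+$, and the map $g\mapsto g_v$ is induced by $\sigma_v$.

Now a) and b) follow from Lemma \ref{triples} b) and the inclusions $K(G)\le L\le M\le M'$. If $\cd G<\infty$, then $\cd K(G)\le2\cd G+2$ by Lemmas \ref{dim} and \ref{triples}. Lemma \ref{dim}, applied to the Bass--Serre trees of $L$, $M$ and $M'$, then gives c).
\end{proof}

The letter $u$ comes from the embedding trick of Higman, Neumann and Neumann \cite{HNN}. It keeps the generating set $X$ fixed, so that we can iterate. The letters $s_v$ ensure that only the one substitution $\sigma$ is iterated, as in Lysenok's presentation used in \cite{Gr98}. Put
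$$B_k=\Big\langle X\ \Big|\ \bigcup_{0\le l<k}\sigma^l(R_0)\Big\rangle,\qquad B=\Big\langle X\ \Big|\ \bigcup_{l\ge0}\sigma^l(R_0)\Big\rangle .$$
Then $B_0=F(X)$, $B_{k+1}=B_k^+$ and $B^+=B$. The group $B$ is the direct limit of the epimorphisms $B_k\to B_{k+1}$.

\begin{prop}\label{base} The group $B$ is torsion-free and contains $A$ and $\Z^r$ for every $r$. Every finitely presented subgroup of $B$ has finite cohomological dimension.
\end{prop}

\begin{proof} By Lemma \ref{step} c) and induction, $\cd B_k<\infty$ for all $k$. So every $B_k$ is torsion-free, and so is the direct limit $B$. Since $B^+=B$, Lemma \ref{step} b) shows that $B$ contains $A$, $\Z$ and $B\times B$. Hence it contains every $\Z^r$.

Let $P\le B$ be finitely presented. Choose words in $X$ for its generators. Its finitely many defining relations already hold in some $B_k$, so the inclusion $P\to B$ factors through a homomorphism $P\to B_k$. This homomorphism is injective, so $\cd P\le\cd B_k<\infty$.
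\end{proof}

The following result, together with Proposition \ref{base}, proves Theorem B.

\begin{theorem} The finitely presented group
$$E=\langle X,t\mid R_0,\ t^{-1}\xi t=\sigma(\xi)\ (\xi\in X)\rangle$$
contains $B$, is torsion-free and of type $F_\infty$, and satisfies b) and c) of Theorem B. It does not contain $F$.
\end{theorem}

\begin{proof} We divide the proof into three steps.

{\bf Step 1.} Since $B^+=B$, Lemma \ref{step} a) shows that each $\sigma_v$ induces an injective endomorphism $\alpha_v$ of $B$. Put $\varphi=\alpha_0$. In $E$ the word $\sigma^l(\rho)$ equals $t^{-l}\rho t^l$, so all the relators of $B$ hold in $E$. Thus $E$ is the ascending HNN extension of $B$ along $\varphi$.

By the definition of $R_0$, the endomorphisms $\alpha_v$ satisfy the hypotheses of Proposition \ref{filling}. Hence $E$ is of type $FP_\infty$. Being finitely presented, it is of type $F_\infty$.

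{\bf Step 2.} Let $\chi:E\to\Z$ send $t$ to $1$ and $B$ to $0$. Its kernel is the ascending union $N=\bigcup_{k\geq 0}t^kBt^{-k}$. Every finitely generated subgroup of $N$ therefore embeds in $B$. By Proposition \ref{base}, the group $E=N\rtimes\Z$ is torsion-free and b) holds.

{\bf Step 3.} Suppose that $P\le E$ is non-trivial, finitely presented and contains a copy of $P\times P$. Then $P$ contains $P^r$, and hence $\Z^r$, for every $r$. So $\cd P=\infty$. Also $E$ contains a direct product $P_1\times P_2\times P_3$ with each $P_i\simeq P$. By b) no $P_i$ lies in $N$, so each $\chi(P_i)$ has finite index in $\Z$.

Let $J=N\cap(P_1\times P_2\times P_3)$. The image of $J$ in $P_1\times P_2$ consists of the elements that $\chi$ sends into $\chi(P_3)$, so it has finite index. The same holds for the other two pairs. By Theorem \ref{VSP} the group $J$ is finitely presented, so $\cd J<\infty$ by b). But $P_1\times P_2\times P_3\simeq J\rtimes\Z$, which contradicts $\cd P=\infty$. This proves c).

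Finally, $F$ is finitely presented and contains $F\times F$, as the stabiliser of $1/2$ in its action on $[0,1]$. By c) it does not embed in $E$.
\end{proof}

\section{Amenable groups of type $F_n$}

In this section we prove Theorem C. Here we check the hypothesis of Theorem A without showing that $T$ is nilpotent.

Let $\Gamma$ be a finitely generated self-similar group over the alphabet $\mathcal A=\{0,\dots,d-1\}$, see \cite{Nek}. Thus $\Gamma$ acts faithfully on the set $\mathcal A^\omega$ of infinite words, and $g(a\zeta)=g(a)\,g|_a(\zeta)$ for $a\in\mathcal A$, with {\it sections} $g|_a\in\Gamma$. Iterating gives sections at every level. We assume that $\Gamma$ is {\it contracting}. This means that there is a finite set $\mathcal N\subseteq\Gamma$ such that, for each $g$, all sections of $g$ at sufficiently deep levels lie in $\mathcal N$.

Call a finite set $S\subseteq\Gamma$ {\it admissible} if it contains $\mathcal N$ and $1$ and is closed under inverses and sections. Each element has finitely many sections, so $\Gamma$ is the directed union of its admissible subsets.

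Fix $n\ge2$ and put $\Omega=\{0,\dots,n\}\times\Z_{\ge0}$. Let $H$ be Houghton's group, which consists of the permutations of $\Omega$ that are eventually a translation on each of the $n+1$ rays. It is (locally finite)-by-abelian and $k$-transitive for every $k$. Brown proved in \cite{Brown} that it is of type $F_n$. The pointwise stabiliser of a finite subset of $\Omega$ is isomorphic to $H$, as one sees by renumbering the rays.

Let $W=\Gamma^{(\Omega)}\rtimes H$ be the restricted permutational wreath product. It is finitely generated, and it acts faithfully on $\Omega\times\mathcal A^\omega$ by
$$w(o,\zeta)=(h(o),w_o(\zeta)),$$
where $h$ is the image of $w$ in $H$. We call the elements $w_o\in\Gamma$ the {\it labels} of $w$.

For $o=(j,r)\in\Omega$ and $a\in\mathcal A$ put $oa=(j,dr+a)$. This identifies $\Omega\times\mathcal A$ with $\Omega$. Conjugation by the bijection $(o,a\zeta)\mapsto(oa,\zeta)$ sends $w$ to the map
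\begin{equation}\label{phi}
\varphi(w):(oa,\zeta)\mapsto\big(h(o)\,w_o(a),\ w_o|_a(\zeta)\big).
\end{equation}
This map lies in $W$, because almost all labels of $w$ are trivial. So $\varphi$ is an injective endomorphism of $W$, and the labels of $\varphi(w)$ are the first level sections of the labels of $w$. Let $E$ be the ascending HNN extension of $W$ along $\varphi$.

The next lemma adapts the standard finitely presented cover of a contracting group, compare \cite[Section 2.13]{Nek}.

\begin{lemma}\label{fp} The group $E$ is finitely presented.
\end{lemma}

\begin{proof} Let $S$ be an admissible generating set of $\Gamma$. Let $\widetilde\Gamma$ be the group with generators $[s]$, $s\in S$, and relations $[s][s']=[ss']$ whenever $s,s',ss'\in S$. Since $(ss')|_a=s|_{s'(a)}\,s'|_a$, the rule $[s]|_a=[s|_a]$ defines a homomorphism $\widetilde\Gamma\to\widetilde\Gamma^{\mathcal A}\rtimes Sym(\mathcal A)$. Hence (\ref{phi}) defines an endomorphism $\widetilde\varphi$ of $\widetilde W=\widetilde\Gamma^{(\Omega)}\rtimes H$ that lifts $\varphi$.

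The groups $\widetilde\Gamma$ and $H$ are finitely presented, the point stabilisers in $H$ are finitely generated, and $H$ has two orbits on $\Omega\times\Omega$. By Cornulier's theorem \cite{Cor} these conditions imply that $\widetilde W$ is finitely presented. Therefore so is
$$\widetilde E=\langle\widetilde W,t\mid t^{-1}wt=\widetilde\varphi(w),\ w\in\widetilde W\rangle.$$

Suppose that $s_1\cdots s_l=1$ in $\Gamma$, where $s_p\in S$. Choose $k$ such that all level $k$ sections of all the products $s_p\cdots s_l$ lie in $\mathcal N$. A level $k$ section of $[s_1]\cdots[s_l]$ has the form $[s_1']\cdots[s_l']$, where every $s_p'\cdots s_l'$ lies in $S$ and $s_1'\cdots s_l'=1$. So it is trivial in $\widetilde\Gamma$. Also $[s_1]\cdots[s_l]$ acts trivially on $\mathcal A^k$.

It follows that every element of the kernel of $\widetilde W\to W$ is killed by a power of $\widetilde\varphi$. This kernel therefore dies in $\widetilde E$, and $\widetilde E\simeq E$.
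\end{proof}

\begin{prop}\label{FPn} The group $E$ is of type $FP_n$.
\end{prop}

\begin{proof} Let $C$ be the standard resolution of $W$, so $C_k$ has the $\Z$-basis $W^{k+1}$. For admissible $S$, let $C(S)$ be the subcomplex spanned by the tuples $(w_0,\dots,w_k)$ such that all labels of all $w_p^{-1}w_q$ lie in $S$. It is a complex of free $\Z W$-modules, and $C$ is the directed union of the $C(S)$. Applying $\varphi$ to each entry gives a $\varphi$-map $f$ that preserves every $C(S)$. Let $\Pi=(\Z E)^I$.

{\bf Step 1.} We claim that the natural map
\begin{equation}\label{comp}
H_i(\Pi\otimes_WC(S))\to H_i(\Z E\otimes_WC(S))^I
\end{equation}
is bijective for $i\le n-1$.

Call a non-negative complex $D$ of $\Z W$-modules {\it good} if the natural map of hyperhomology groups $Tor_i^{\Z W}(\Pi,D)\to Tor_i^{\Z W}(\Z E,D)^I$ is bijective for $i\le n-1$. If a chain map is an isomorphism on homology in degrees at most $n$, then its source is good if and only if its target is good. A complex of modules of type $FP_n$ is good. To see this, use the spectral sequence $E^1_{p,q}=Tor_q^{\Z W}(\Pi,D_p)$. By Lemma \ref{BE} a) its rows $1\le q\le n-1$ vanish, and its row $q=0$ is $(\Z E\otimes_WD)^I$.

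Identify $W/H$ with $\Gamma^{(\Omega)}$. Let $P$ be the simplicial set of tuples $(g_0,\dots,g_k)$ in $\Gamma$ with all $g_p^{-1}g_q\in S$. Let $Z$ be the simplicial set of tuples $(c_0,\dots,c_k)$ in $\Gamma^{(\Omega)}$ whose value at each $o\in\Omega$ lies in $P$. Let $D$ be the chain complex of $Z$. Writing $w_p=c_ph_p$ with $h_p\in H$, we see that $C(S)$ is the chain complex of the product of $Z$ with the contractible simplicial set of all tuples in $H$. So the $W$-equivariant projection $C(S)\to D$ is an isomorphism on homology.

Call $o\in\Omega$ {\it active} for a simplex of $Z$ if $c_0(o),\dots,c_k(o)$ are not all equal. Let $D^m\subseteq D$ be the subcomplex spanned by the simplices with at most $m$ active points. Let $\overline P$ be $P$ with all constant tuples collapsed to a base point. It has one vertex, so it is connected. For $m\ge1$ the quotient $D^m/D^{m-1}$ is a direct sum of copies of the reduced chain complex of the $m$-fold smash power of $\overline P$. There is one copy for each choice of the $m$ active points and of the values at the other points. By the K\"unneth formula, $D^m/D^{m-1}$ has no homology in degrees below $m$. Hence $D^{n+1}\to D$ is an isomorphism on homology in degrees at most $n$.

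Each term of $D^{n+1}$ is a permutation module. Every orbit contains a simplex with $c_0=1$. For such a simplex all $c_p$ take values in $S$ and are supported on the active set. Since $H$ is highly transitive, there are finitely many orbits in each degree. The stabiliser of such a simplex lies between the pointwise and the setwise stabiliser in $H$ of the active set, so it is of type $FP_n$. Thus $D^{n+1}$ consists of modules of type $FP_n$. It follows that $D^{n+1}$, $D$ and $C(S)$ are good, which proves the claim.

{\bf Step 2.} Let $z$ be a cycle of $C(S)$ of degree $i\ge1$. Then $z=\partial y$ with $y\in C(S')$ for some admissible $S'$. For large $k$ all level $k$ sections of the elements of $S'$ lie in $\mathcal N\subseteq S$, so $f^k(y)\in C(S)$. Hence $f$ is locally nilpotent on $H_i(C(S))$.

It follows that $T$ is locally nilpotent on $H_i(\Z E\otimes_WC(S))=\Z E\otimes_WH_i(C(S))$. So $1-T$ is bijective on this group, and hence on any direct power of it.

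{\bf Step 3.} The map (\ref{comp}) commutes with $T$. By Steps 1 and 2, the map $1-T$ is bijective on $H_i(\Pi\otimes_WC(S))$ for $1\le i\le n-1$. The direct limit of these groups over all admissible $S$ is $H_i(W,\Pi)$, so $1-T$ is bijective on $H_i(W,\Pi)$ too. Now apply Theorem \ref{A}.
\end{proof}

We finish with the proof of Theorem C.

\begin{theorem} The group $E$ is of type $F_n$ and contains $\Gamma$, and it is amenable if $\Gamma$ is amenable. For a suitable $\Gamma$ it is amenable but not subexponentially amenable.
\end{theorem}

\begin{proof} By Lemma \ref{fp} and Proposition \ref{FPn}, the group $E$ is of type $F_n$, and it contains $\Gamma$ by construction. If $\Gamma$ is amenable, then so is $W$, because $H$ is. Then $E$ is amenable, since it is an extension of an ascending union of copies of $W$ by $\Z$.

Take for $\Gamma$ the Basilica group. It is finitely generated, contracting and not subexponentially amenable \cite{GZ}, and it is amenable \cite{BV}. The class of subexponentially amenable groups is closed under subgroups and contains all elementary amenable groups. Hence $E$ belongs to neither class.
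\end{proof}

\end{document}
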